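\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainagain}{Theorem \ref{Main}}
{\theoremstyle{definition}\newtheorem{defn}[theorem]{Definition}}

\newcommand{\h}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vol}{\operatorname{vol}}

\title{The Homeomorphism Problem for 3-Manifolds in Single Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the homeomorphism problem for compact orientable 3-manifolds with empty or toral boundary can be solved in time
\[ 2^{O(t)}, \]
where $t$ is the number of tetrahedra in the input. The previous bounds were $2^{2^{t^{O(t)}}}$ for closed hyperbolic manifolds and a tower of exponentials of unspecified height for closed manifolds in general. We cut each manifold into geometric pieces of linear total size, and then identify the pieces, chiefly through representations of their fundamental groups. It follows that the equivalence of two knots with $c$ crossings can be decided in time $2^{O(c)}$.
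\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given two triangulated 3-manifolds, how long does it take to decide whether they are homeomorphic? Throughout this paper manifolds are orientable. That the question can be decided at all is a consequence of Perelman's proof of the Geometrisation Conjecture, as explained in \cite{ScottShort, Kuperberg19}.

Much less is known about runtime. Kuperberg \cite{Kuperberg19} proved that for closed manifolds it is bounded by a tower of exponentials of some fixed height, and asked what that height might be. This is still recorded as the best general bound in \cite{TT}. For closed manifolds which are promised to be hyperbolic, Scull \cite{ScullHomeo} obtained the explicit bound $2^{2^{t^{O(t)}}}$. Some special recognition problems are known to lie in NP, including those for the 3-sphere \cite{Ivanov, Schleimer}, elliptic manifolds \cite{LS} and Seifert fibred spaces with boundary \cite{Jackson}. In the other direction, Lackenby \cite{LackenbyHard} showed that the general problem is at least as hard as graph isomorphism.

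We reduce Scull's bound to a single exponential with linear exponent, and we remove the hypothesis of hyperbolicity. In particular, Kuperberg's tower can be taken to have just one exponential.

\begin{theorem}\label{Main}
Let $M_1$ and $M_2$ be compact connected oriented 3-manifolds whose boundaries are empty or unions of tori, each triangulated by at most $t$ tetrahedra. In time
\[ 2^{O(t)} \]
we can decide whether there is an orientation preserving homeomorphism between them, and hence also whether they are homeomorphic.
\end{theorem}

The theorem applies to knot exteriors. For knots, the bound on Reidemeister moves of Coward and Lackenby \cite{CL} is a tower of exponential height. Lackenby \cite{LackenbyPoly} has recently given an exponential time algorithm to recognise any one fixed link type, with a bound depending on that type. The following bound is uniform.

\begin{corollary}\label{Knots}
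Given two knot diagrams with at most $c$ crossings, we can decide in time $2^{O(c)}$ whether they represent isotopic unoriented knots.
\end{corollary}

The proof has two main ingredients. The first, which combines Theorems \ref{Verify} and \ref{Isometries}, deals with hyperbolic manifolds, closed or cusped.

\begin{theorem}\label{IntroHyp}
Given a triangulation by $t$ tetrahedra of a compact 3-manifold with finite volume hyperbolic interior, we can compute the holonomy and a Dirichlet polyhedron exactly, in time $2^{O(t)}$. Given two such manifolds, we can list in the same time the orientation preserving isometries between them, with their actions on the homology of the boundary.
\end{theorem}

The second reduces the problem to geometric pieces. It is essential that the pieces have linear size, since we go on to spend exponential time on each. We call a manifold \emph{atoroidal} if every embedded incompressible torus in it is boundary parallel.

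\begin{theorem}\label{IntroCut}
Let $M$ be as in Theorem \ref{Main}. In time $2^{O(t)}$ we can express $M$ as an oriented connected sum of copies of $S^1\times S^2$, solid tori, and irreducible manifolds with incompressible boundary, and cut the last of these along incompressible tori into atoroidal pieces. The pieces are triangulated by $O(t)$ tetrahedra in total, and the gluings are given by their actions on the homology of the tori.
\end{theorem}

Several of our tools have a history. Finding a hyperbolic structure on the representation variety and confirming it with Poincar\'e's Polyhedron Theorem goes back to Riley \cite{Riley} and to Casson and Manning \cite{Manning}. Effective real algebraic geometry was applied to these questions in \cite{Kuperberg19, ScullSystole, ScullHomeo}. Lemma \ref{Tube} is due in the closed case to White \cite{White}, by a different method. The procedure in Section \ref{SecThick} is modelled on Stallings' folding of graphs. Lemma \ref{Cut} adapts Matveev's proof that cutting does not increase complexity \cite[Chapter 4]{Matveev}, and is close to the use of parallelity bundles in \cite{LackenbyNorm, HH}. For lens spaces we use Reidemeister torsion, as does Kuperberg \cite{KuperbergLens}.

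\subsection{Future Work}
We do not claim that $2^{O(t)}$ is optimal, and we do not know whether the problem lies in NP. A subexponential algorithm would in particular recognise the 3-sphere in subexponential time, which to our knowledge is open. We do not treat non-orientable manifolds or boundary of higher genus.

\subsection{Outline of the Algorithm}
We cut along normal spheres and tori one at a time, in a type of handle structure whose size is unchanged by cutting. For each piece we then sample every component of a representation variety. If the piece is hyperbolic then one sample is the holonomy, but its generators may move a basepoint an exponential distance. A ball of that radius contains doubly exponentially many orbit points, so we cannot search it.

Instead we straighten the triangulation and repeatedly identify parts of it which land close together. Because the straightening has degree one, this process finds every element of small displacement in the thick part, and the words involved have only exponential length. These elements determine a Dirichlet polyhedron and all isometries. Seifert fibred pieces are identified from annuli or from a straight map to the base orbifold. Finally, we compare the ways in which the pieces are glued by solving exponentially many small graph isomorphism problems.

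\section{Outline of the Paper}

Section \ref{SecPoly} recalls the algebraic algorithm we need and sets up straight maps. Section \ref{SecCut} proves Theorem \ref{IntroCut}. In Section \ref{SecThick} we list the short elements of a hyperbolic 3-manifold group, and in Section \ref{SecHyp} we deduce Theorem \ref{IntroHyp}. Section \ref{SecSeifert} treats Seifert fibred pieces, and Section \ref{SecCompare} completes the proof of Theorem \ref{Main}.

We call a quantity \emph{exponential} if it is at most $2^{O(t)}$. All implied constants are universal, and ``we can compute'' always means in exponential time. A polynomial in exponential quantities is exponential. We may therefore cut, subdivide, and compute homology and linking numbers in complexes of exponential size. We often run a procedure on each member of a list of candidates, knowing that it works for one of them. A run is abandoned if a step is impossible or if it exceeds the time needed for the correct candidate. After two barycentric subdivisions, all triangulations are simplicial. Standard facts about geometrisation and Seifert fibred spaces can be found in \cite{AFW, Hatcher}.

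\section{Polynomial Equations and Straight Maps}\label{SecPoly}

\begin{theorem}[{\cite[Chapter 13]{BPR}}]\label{Sample}
Given an integer polynomial in $k$ variables, of degree at most $d\geq 2$ and with coefficients of at most $\tau$ bits, one can find a point in every connected component of its real zero set in time $\tau^{O(1)}d^{O(k)}$. The coordinates of each point are given as rational polynomials in one real algebraic number of degree $d^{O(k)}$, using $\tau d^{O(k)}$ bits in all.
\end{theorem}

Let $X$ be a compact 3-manifold with $O(t)$ tetrahedra and empty or toral boundary. Present $\Gamma=\pi_1X$ with a generator for each edge outside a spanning tree and a relation for each triangle.

\begin{corollary}\label{Candidates}
Let $G$ be $SL_2(\C)$, $SO^+(2,1)$ or $SO(4)$. We can compute a list of representations which meets every component of $\operatorname{Hom}(\Gamma,G)$. For $SL_2(\C)$ we may instead use the subvariety on which two generators of each peripheral subgroup have trace $\pm2$. Each listed representation is defined over a number field of exponential degree, and takes a word of length $k$ to a matrix described by $k2^{O(t)}$ bits.
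\end{corollary}

\begin{proof}
The variety is defined by $O(t)$ equations of bounded degree in $O(t)$ real variables. For the trace conditions, represent the generators by simple edge loops in the boundary, whose total length is $O(t)$, and add variables for the partial products. Apply Theorem \ref{Sample} to the sum of the squares of the equations. Bit size grows at most linearly under multiplication once denominators are cleared.
\end{proof}

We call the listed representations \emph{candidates}. Arithmetic, sign tests and equations in boundedly many unknowns over these fields take polynomial time. We never combine more than a bounded number of the fields. Distances are only compared exactly with thresholds whose hyperbolic cosines are chosen to be rational.

\begin{defn}[Straight Map]\label{Straight}
Let $\Gamma$ act on $\h^2$ or $\h^3$ by a candidate. Its generators move a fixed basepoint an exponential distance. Place the vertices of the universal cover $\tilde X$ equivariantly, so that adjacent vertices are an exponential distance apart. Order the vertices of $X$ and extend over each simplex by geodesic coning. The resulting equivariant map $f$ is a \emph{straight map}.
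\end{defn}

The image of a simplex is the convex hull of its vertices, and $f$ is injective on it unless the image is degenerate. By convexity of the metric, $f$ has exponential Lipschitz constant on each simplex. Fix $\delta>0$. After $O(t)$ barycentric subdivisions we obtain a triangulation $X'$, with an exponential number $n$ of simplices, in which every simplex has image of diameter less than $\delta/2$. For each vertex $v$ of $\tilde X'$ we choose a point $x_v$ within $\delta/2$ of $f(v)$. We do so equivariantly, taking rational points for a set of orbit representatives. Thus
\[ f(\sigma)\subset B(x_v,\delta)\quad\text{whenever $v$ is a vertex of a simplex $\sigma$ of $\tilde X'$.} \]

We shall use degree in the following form. Let $f$ be a proper map from an oriented 3-manifold to $\h^3$, let $C$ be a compact connected set missing the image of the boundary, and let $E$ be open and closed in $f^{-1}(C)$. Then $E$ has a local degree at each $y\in C$, which is independent of $y$. It is additive, depends only on $E\cap f^{-1}(y)$, and is zero if that set is empty. The same holds for proper maps to $\h^2$, with the degree taking values in $H^2_c$ of the domain.

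\section{Cutting Along Normal Surfaces}\label{SecCut}

In this section $X$ is a compact 3-manifold bounded by spheres and tori, and $\hat X$ is obtained by filling the spheres with balls.

\begin{defn}[Simple Handle Structure]
A decomposition of $X$ into 0-, 1- and 2-handles is \emph{simple} if the following hold. Each 1-handle meets the 2-handles in two or three strips; this number is its \emph{valence}. On each 0-handle, the graph whose vertices come from 1-handles and whose edges come from 2-handles is homeomorphic to a circle, a theta graph or $K_4$. The \emph{size} of the structure is the number of 1-handles of valence three.
\end{defn}

Given $M$, cone off its boundary tori, take the dual handle structure and omit the neighbourhoods of all vertices. This gives a simple handle structure of size $O(t)$ with $\hat X=M$. A component of size zero is an $I$-bundle over a closed surface.

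A closed surface is \emph{normal} if it meets the 2-handles in copies of their cores, the 1-handles in bands joining distinct strips, and the 0-handles in discs whose boundaries follow cycles of the graph. Each component of $\partial X$ can be pushed in to a normal surface, which we call a \emph{boundary copy}. Haken's procedure makes any closed surface normal by isotopies, compressions and deletion of trivial spheres \cite[Section 3.4]{Matveev}. Each step removes a curve of intersection or lowers the number of intersections with the cocores of the 2-handles, so it runs in polynomial time.

\begin{lemma}\label{Cut}
Let $X$ be connected, with positive size $s=O(t)$ and $O(s)$ handles. Let $F$ be a normal sphere or torus with exponentially many discs which is not a boundary copy. We can compute a simple handle structure on $X$ cut along $F$, again of total size $s$, in which a component of size $s'$ has $O(s'+1)$ handles. The components of size zero are twisted $I$-bundles. We can also compute the identifications between the homology groups of the old and new boundary tori.
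\end{lemma}

\begin{proof}
Cut every handle along $F$. A 1-handle of valence three yields exactly one of valence three, and all other new 1-handles have valence two. A 0-handle with graph $K_4$ is cut like a tetrahedron by triangles and quadrilaterals, giving either one $K_4$ or two theta graphs, together with circles. A theta graph gives one theta graph and circles, and a circle gives circles. So the new structure is simple and has size $s$. If a component of size zero were a product, its two boundary components would be normally parallel in $X$. They cannot both lie in $\partial X$, and they cannot both be copies of $F$ since $\partial X\neq\emptyset$. So $F$ would be a boundary copy.

We now amalgamate handles. Whenever a 1-handle joins two distinct 0-handles, one of which has graph a circle, merge all three into one 0-handle. When this is no longer possible, look for a 1-handle of valence two meeting two distinct 2-handles, merge all three into one 2-handle, and repeat. Both moves preserve simplicity and size.

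In a component of size $s'>0$, every 0-handle and every 2-handle now meets a 1-handle of valence three. So there are at most $s'$ of the former and $3s'$ of the latter. The Euler characteristic is half that of the boundary, hence non-negative, so there are at most $4s'$ 1-handles. A component of size zero ends with one 0-handle, one 2-handle and at most two 1-handles. Amalgamation only regroups the cells of an exponential complex, so curves on the boundary can be followed through it.
\end{proof}

\begin{lemma}\label{Count}
Starting from a structure with $O(t)$ handles, at most $O(t)$ such cuts can be made in succession.
\end{lemma}

\begin{proof}
Consider the graph dual to the cuts. Its first Betti number is at most $b_1(X)=O(t)$. It has at most $O(t)$ vertices of positive size. The other vertices give disjoint one-sided surfaces, which are independent in $H_2(X;\Z/2)$, so there are $O(t)$ of these too. Hence it has $O(t)$ edges.
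\end{proof}

Normal surfaces are described by the number of discs of each type. These numbers satisfy $O(t)$ matching equations, each with boundedly many terms. We can list the extremal rays of the cone of non-negative solutions by running through all possible supports. By Hadamard's inequality, their primitive vectors have exponential entries. Where such a vector represents an embedded surface, its least two-sided multiple is called a \emph{vertex surface}. The same remarks apply to normal surfaces in triangulations \cite{HLP}.

\begin{lemma}\label{Spheres}
We can compute an oriented decomposition of $M$ as a connected sum of $b$ copies of $S^1\times S^2$ and irreducible manifolds $\hat X_i$, where the $X_i$ have $O(t)$ handles in total. In particular, we can decide whether $M$ contains a non-separating sphere.
\end{lemma}

\begin{proof}
Suppose a component $X$ contains a normal sphere $S$ which is not a boundary copy. We claim that it contains a vertex sphere with the same property. The vector of $S$ is a positive combination of vertex surfaces supported within the support of $S$. One of them, $V$, has positive Euler characteristic and so is a sphere. Suppose $V$ is the copy of a boundary component $B$. Then for each disc of $B$ on a 0-handle, $S$ contains a parallel normal disc. The nearest such discs match across the 1- and 2-handles and define a covering $B\to S$. As $S$ is a sphere, it is then a copy of $B$. This contradiction proves the claim.

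Cut along such vertex spheres in components of positive size for as long as possible, using Lemmas \ref{Cut} and \ref{Count}. Each resulting $\hat X_i$ is irreducible. For size zero this is clear, and otherwise normalising an essential sphere would give a normal sphere which is not a boundary copy. Take $b$ to be the first Betti number of the dual graph. A non-separating sphere exists exactly when $b>0$.
\end{proof}

\begin{theorem}[Jaco and Tollefson {\cite[Corollary 6.8]{JT}}]\label{JT}
Let $N$ be a compact orientable irreducible triangulated 3-manifold with incompressible boundary. If $N$ contains an essential torus, that is, one which is incompressible and not boundary parallel, then some vertex surface is an essential torus. The same holds for annuli.
\end{theorem}

Their statement is that all vertex surfaces in the carrier of a least weight essential torus or annulus are essential tori or annuli. In the first case they are all closed, and in the second at least one is not, which gives the form above.

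\begin{proof}[Proof of Theorem \ref{IntroCut}]
We begin with a test for compressibility. The double of an irreducible manifold with incompressible boundary is irreducible, while a compressing disc for a boundary torus doubles to a non-separating sphere. So Lemma \ref{Spheres}, applied to a double, decides whether an irreducible summand is a solid torus. If $N$ is irreducible with incompressible boundary, it likewise decides whether a torus $F\subset N$ is incompressible: we double $N$ cut along $F$.

Apply Lemma \ref{Spheres} to $M$ and set aside the solid tori. For a remaining component $X$ of positive size, subdivide the handles to triangulate $\hat X$ with $O(t)$ tetrahedra. Push each vertex torus of this triangulation into $X$ and normalise it with respect to the handles. If the result contains a torus $F$ which is not a boundary copy, cut along $F$ using Lemma \ref{Cut}, and keep the cut if $F$ is incompressible in $\hat X$. Repeat with the new handle structures. The auxiliary triangulation is discarded each time, so the total size never grows. By Lemma \ref{Count} the process stops after $O(t)$ cuts.

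At that point every $\hat X$ is atoroidal. This is clear for size zero. Otherwise, if $\hat X$ contained an essential torus, Theorem \ref{JT} would provide an essential vertex torus. By irreducibility, normalising it only splits off spheres and preserves its isotopy class in $\hat X$, so we could have cut again. Triangulating the final handle structures takes $O(t)$ tetrahedra in total.
\end{proof}

\section{Exploring the Thick Part}\label{SecThick}

Let $X$ have $O(t)$ tetrahedra and finite volume hyperbolic interior, so that $\vol(X)=O(t)$. Take the candidates in $SL_2(\C)$ with peripheral traces $\pm2$. The holonomy lifts to $SL_2(\C)$, and by local rigidity \cite{Weil, GR} the conjugates of a lift form a component of this variety. So some candidate $\rho$ is discrete and faithful. In this section $\Gamma$ acts on $\h^3$ by $\rho$; the next section explains how to recognise it.

We store an element of $\Gamma$ as the tuple of its images under \emph{all} the candidates. This determines the element, whether or not we know which candidate is $\rho$.

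Fix $\epsilon$ slightly less than the Margulis number $0.1$ (see \cite{Meyerhoff}), and put $\delta=\epsilon/100$. Define
\[ \ell(x)=\min_{\gamma\neq1}d(x,\gamma x),\qquad K=\{x\in\h^3:\ell(x)\geq\epsilon\}. \]
The function $\ell$ is 2-Lipschitz. The components of $\h^3\setminus K$ are horoballs and tubes about geodesics, with abelian stabilisers. We call them the \emph{thin components}.

\begin{lemma}\label{Geometry}
\begin{enumerate}
\item If $\ell(x)\geq\epsilon/4$, then $x$ is within distance $3$ of $K$, and any ball of radius $r$ contains $O(e^{2r})$ points of $\Gamma x$.
\item Points $y,y'\in K$ at distance $d$ are joined by a path in $K\cap\bar B(y,d)$ of length at most $\pi\sinh(d/2)$.
\item There is $D_0=O(t)$ such that any point of $K$ is within $D_0$ of the orbit of any other. The cusp tori of $K/\Gamma$ have diameter $O(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose two points lie at distance $r$ from a geodesic, and differ by a translation $z$ along it and an angle $|\theta|\leq\pi$ around it. Their distance $d$ satisfies
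\[ \sinh^2(d/2)=\cosh^2r\,\sinh^2(z/2)+\sinh^2r\,\sin^2(\theta/2). \]
Increasing $r$ by $3$ multiplies $\sinh(d/2)$ by at least $\cosh 3>10$, and the same is true on moving out of a horoball. This gives the first claim of (1), and the second is a comparison of volumes.

The formula also shows that the shortest path between the two points on the cylinder has length at most $\pi\sinh(d/2)$ and stays within $d$ of its start. On a horosphere the length is $2\sinh(d/2)$. To prove (2), replace each part of the geodesic $[y,y']$ lying in a thin component by such a path, and use superadditivity of $\sinh$.

Finally, $K/\Gamma$ is connected and is covered by $O(\vol X)$ balls of radius $\epsilon$. The cusp tori have area $O(\vol X)$ and no essential loop shorter than $\epsilon$. This gives (3).
\end{proof}

We now choose a straight map $f$. Put the representative of each interior vertex at a fixed basepoint. Put a vertex of a lifted boundary torus $\tilde T$ at a point moved less than $\epsilon/8$ by some non-trivial element stabilising $\tilde T$. Such points form a horoball, which therefore contains $f(\tilde T)$. The map $f$ is proper, and has degree $\pm1$ over $K$ because it induces a homotopy equivalence relative to the cusps.

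Call a vertex $v$ of $\tilde X'$ \emph{thick} if $\ell(x_v)\geq\epsilon/2$, and let $Y$ be the union of the simplices whose vertices are all thick. Every other simplex maps into a thin component. So $f^{-1}(K)$ lies in the interior of $Y$, and each component of $Y$ has a degree over $K$.

\begin{lemma}\label{MainComponent}
Exactly one component $Z$ of $Y$ has non-zero degree. It is $\Gamma$-invariant and has degree $\pm1$. For each component $\Omega$ of $\tilde X\setminus Z$, the frontier of $\Omega$ maps into a single thin component, which is preserved by the stabiliser of $\Omega$.
\end{lemma}

\begin{proof}
A component of non-zero degree covers $K$. By properness there are finitely many such components, so each has a stabiliser of finite index. Let $Z$ be one of them and $\Omega$ a component of its complement. The subcomplexes $\bar\Omega$ and $\tilde X\setminus\Omega$ are connected and $H_1(\tilde X)=0$. By Mayer--Vietoris their intersection, the frontier of $\Omega$, is connected. Each of its points lies in a simplex not contained in $Y$, so it maps into a single thin component. Any element preserving $\Omega$ preserves that component. Hence $\Omega$ has abelian stabiliser.

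A second component of non-zero degree would lie in some $\Omega$, and then a finite index subgroup of $\Gamma$ would preserve $\Omega$. This is impossible. The remaining claims follow from uniqueness.
\end{proof}

Let $V$ be the set of vertices in or adjacent to $Z$. Then $\ell(x_v)\geq\epsilon/4$ for all $v\in V$. Give $\tilde X'$ the path metric $d'$ in which simplices are regular with unit edges. If $u,v$ are orbit representatives, chosen near the lifted spanning tree, then $\gamma$ has word length $O(d'(u,\gamma v)+1)$. The next lemma thus says that elements of small displacement are words of exponential length.

\begin{lemma}\label{WordLength}
If $u,v\in V$ and $d(x_u,x_v)\leq r$, then $d'(u,v)\leq2^{O(t)}e^{r}$.
\end{lemma}

\begin{proof}
Let $c$ be a path in $K$ of length $\lambda$. By Lemma \ref{Geometry}(1), only $O(n(\lambda+1))$ simplices meet $f^{-1}(c)$. The components of their union split $Z\cap f^{-1}(c)$ into open and closed sets of $d'$-diameter $O(n(\lambda+1))$, which we call \emph{strands}. Note also that, by parts (1) and (2) of that lemma, an edge path of length $k$ with vertices in $V$ can be followed at bounded distance by a path in $K$ of length $O(k+1)$.

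The volume of $K/\Gamma$ is bounded below, and the images of the original tetrahedra of $X$ have total volume $O(t)$. So there is $y\in K$ for which
\[ \Pi=Z\cap f^{-1}(y) \]
consists of $m=O(t)$ points. Since $Z/\Gamma$ is connected and has at most $n$ simplices, there is $L=O(n^2)$ with the following property. For any $p,q\in\Pi$ there are $\gamma\in\Gamma$ and a path $c$ in $K$ from $y$ to $\gamma y$, such that $d'(q,\gamma p)\leq L$ and the strands over $c$ have diameter at most $L$.

We sort $\Pi$ into clusters. Begin with singletons and $D=L$. While two clusters are within $d'$-distance $3D$, merge them and replace $D$ by $5D$. At the end $D\leq5^mL$, the clusters have diameter at most $D$, and distinct clusters are more than $3D$ apart.

We claim that all clusters have the same degree at $y$. Take clusters $C\ni p$ and $C'\ni q$, with $\gamma$ and $c$ as above. Let $E$ be the union of the strands meeting $C'\cup\gamma C$. Every point of $E$ is within $2L+D\leq3D$ of both $C'$ and $\gamma C$. Hence $E$ meets $\Pi$ exactly in $C'$, and meets $\gamma\Pi$ exactly in $\gamma C$. Computing the degree of $E$ at the two ends of $c$ proves the claim. The degrees add up to $\pm1$, so there is only one cluster. Therefore $\Pi$ has diameter at most $5^mL$, which is exponential.

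Now fix $p\in\Pi$. Join $u$ to a translate $\gamma_1p$, and $v$ to a translate $\gamma_2p$, by paths of length $O(n)$ through $V$. Then $\gamma_1y$ and $\gamma_2y$ are joined in $K$ by a path of length $O(n+e^{r/2})$. Some strand over it has non-zero degree, and so meets both $\gamma_1\Pi$ and $\gamma_2\Pi$. The bound follows.
\end{proof}

We cannot try all words of exponential length, so we need a way to find the right ones. Fix $R=O(t)$ with $R\geq50$. We build a symmetric $\Gamma$-invariant relation $\sim$ on all the vertices of $\tilde X'$, recording $u\sim\gamma v$ as a triple $(u,v,\gamma)$ with $u,v$ orbit representatives. Start by relating vertices which are equal or adjacent. Then apply the following rule for as long as possible:
\begin{equation}\label{Rule}
\text{if $u\sim v$, $v\sim w$ and $d(x_u,x_w)\leq R$, declare $u\sim w$.}
\end{equation}
We make two exceptions. We refuse a new pair if its group element takes more bits than Lemma \ref{WordLength} and Corollary \ref{Candidates} allow for a pair in $V$. We also refuse it if one of its vertices already has $Cne^{2R}$ partners, where by Lemma \ref{Geometry}(1) the constant $C$ can be chosen so that this never happens to a vertex of $V$.

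The process therefore takes exponential time and requires no knowledge of $V$. When it stops, \eqref{Rule} holds without exception for $u,w\in V$.

\begin{lemma}\label{Folding}
If $u,v\in V$ and $d(x_u,x_v)\leq R-20$, then $u\sim v$.
\end{lemma}

\begin{proof}
For $v\in V$ put $K_v=K\cap\bar B(x_v,20)$. Let $E_v$ be the set of points of $Z\cap f^{-1}(K_v)$ which lie in a simplex having a vertex related to $v$. If $z\in E_v$, then by \eqref{Rule} every vertex of every simplex containing $z$ is related to $v$. So $E_v$ is open and closed in $f^{-1}(K_v)$. Its degree $q(v,y)$ at $y\in K_v$ is thus constant as $y$ moves along a path in $K_v$. Two more consequences of \eqref{Rule} are as follows. If $E_u$ and $E_v$ meet, then $u\sim v$. If $u\sim v$, then $E_u$ and $E_v$ agree over each point of $K_u\cap K_v$.

Say that $y\in K$ is \emph{near} $v$ if $d(y,x_v)\leq4$. Every $v\in V$ has a near point. Suppose $u,v$ are equal or adjacent, with near points $y,y'$. Lemma \ref{Geometry}(2) joins $y$ to $y'$ within $K_u\cap K_v$, so $q(u,y)=q(v,y')$. As $V$ is connected by edges, $q(v,y)$ takes a single value $q$ on all near pairs.

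Fix $y\in K$. As $v$ ranges over the vertices with $y$ near $v$, the sets $E_v\cap f^{-1}(y)$ cover $Z\cap f^{-1}(y)$. Any two are equal or disjoint, and each has degree $q$. The total degree is $\pm1$, so they are all equal and non-empty. Hence two vertices of $V$ with a common near point are related.

For general $u,v$, choose points of $K$ within $3$ of $x_u$ and $x_v$, and join them by the path of Lemma \ref{Geometry}(2). Since $f(Z)\supset K$, we can follow this path by vertices $u=v_0,v_1,\dots,v_k=v$ of $V$ such that consecutive ones have a common near point and $d(x_u,x_{v_i})\leq R$ for all $i$. Induction and \eqref{Rule} give $u\sim v$.
\end{proof}

\begin{theorem}\label{Ball}
We can compute a point $x$ within distance $3$ of $K$ and, for any given $r=O(t)$, the set
\[ A(r)=\{\gamma\in\Gamma:d(x,\gamma x)\leq r\}. \]
For each boundary torus $T$ we can also compute the stabiliser of a lift of $T$ whose horoball lies within $O(t)$ of $x$, together with its identification with $H_1(T)$.
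\end{theorem}

\begin{proof}
We first identify $Z$. Delete each vertex $v$ for which we have found $\gamma\neq1$ with $v\sim\gamma v$ and $d(x_v,\gamma x_v)<\epsilon/2$. No vertex of $Z$ is deleted, and by Lemma \ref{Folding} every vertex of $V\setminus Z$ is. So the 1-skeleton of $Z$ is a component of the remaining graph. By Lemma \ref{MainComponent}, all the other components have abelian stabiliser. We recognise $Z$ by computing generators for each stabiliser from a spanning tree of the quotient graph.

Take $x=x_v$ for an orbit representative $v\in Z$. Lemma \ref{Folding}, with $R\geq r+20$, supplies $A(r)$.

Given $T$, take a shortest edge path in $X'$ from $T$ to $Z/\Gamma$. Lift it to a path from $\tilde T$ to a vertex $u\in Z$. Then $u$ is in the frontier of the component $\Omega$ containing $\tilde T$. The stabiliser of $\tilde T$ preserves $\Omega$, so by Lemma \ref{MainComponent} its horoball contains $f(u)$. Some translate $\gamma x_u$ is within $D_0+6$ of $x$, and Lemma \ref{Folding} finds $\gamma$. We use the lift $\gamma\tilde T$.
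\end{proof}

\section{Finding and Comparing Hyperbolic Structures}\label{SecHyp}

We keep the notation of the previous section. Our first task is to show that $A(r)$ determines the Dirichlet polyhedron for some $r=O(t)$.

\begin{lemma}\label{Tube}
Every tube in $\h^3\setminus K$ has radius $O(t)$.
\end{lemma}

\begin{proof}
Let the tube have radius $r\geq1$ and stabiliser $\langle\gamma\rangle$. The quotient of its boundary is a flat torus whose area is $2\coth r$ times the volume it bounds, and so is $O(t)$. No essential loop on this torus is shorter than $\epsilon$. Its homology therefore has a basis $a,b$ of loops of length $O(t)$, representing $\gamma^j$ and $\gamma^k$ say. The meridian is $\pm(ka-jb)$, so
\[ 2\pi\sinh r\leq O(t)\,(|j|+|k|). \]

The element $\gamma^j$ moves a point of $K\subset f(Z)$ by $O(t)$. By Lemma \ref{WordLength} it is conjugate to a word of exponential length. Let $\xi$ be an eigenvalue of $\rho(\gamma)$, and let $h$ be the logarithmic Weil height. Corollary \ref{Candidates} shows that $h(\xi^j)=|j|h(\xi)$ is exponential, and that $\xi$ has exponential degree $d$. Since $\xi$ is not a root of unity, Dobrowolski's theorem \cite{Dobrowolski} gives $h(\xi)\geq c/d^2$ for a universal $c>0$. So $|j|$ is exponential, and likewise $|k|$.
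\end{proof}

\begin{lemma}\label{Dirichlet}
There is $r_0=O(t)$ such that $A(r_0)$ contains all face pairings of the Dirichlet polyhedron centred at $x$. In particular $A(r_0)$ generates $\Gamma$.
\end{lemma}

\begin{proof}
By Lemmas \ref{Geometry} and \ref{Tube}, every point outside the open horoballs is within some $D_1=O(t)$ of $\Gamma x$. We must show that if $x'$ and $x''$ are both nearest points of $\Gamma x$ to a point $z$, then $d(x',x'')=O(t)$. This is clear unless $z$ lies in a horoball.

Take the horoball to be the region above height $1$ in the upper half space, and let $z'$ be the point at height $1$ below $z$. As $d(z,x')\leq d(z,z')+D_1$, the height of $x'$ is at least $e^{-D_1}$. It is at most $e^3$, since $x'$ is within $3$ of $K$. The horizontal distance from $x'$ to $z$ is at most the diameter of the cusp torus, or a parabolic translate of $x'$ would be nearer to $z$. So $d(z',x')=O(t)$, and the same holds for $x''$.
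\end{proof}

We now run Theorem \ref{Ball} on every candidate $\rho'$, obtaining a point $x$ and a set $A$ which purports to be $A(r_0)$. Let $D$ be the set of points at least as close to $x$ as to each $\rho'(a)x$, for $a\in A$. In the Klein model this is an intersection of exponentially many half spaces, so we can compute its faces. We say that $\rho'$ \emph{passes} if the following hold.
\begin{itemize}
\item The polyhedron $D$ has finite volume, that is, it lies in the closed unit ball.
\item Each face $F$ lies in the bisector of $x$ and $\rho'(a_F)x$ for some $a_F\in A$ such that $\rho'(a_F)^{-1}$ takes $F$ onto a different face $F'$, and $a_{F'}=a_F^{-1}$ as tuples.
\item Around each cycle of edges the product of the $a_F$ is the identity tuple, and the dihedral angles add up to $2\pi$.
\end{itemize}
Once the product is trivial the angle sum is a multiple of $2\pi$, so it can be checked numerically.

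\begin{theorem}\label{Verify}
For any $X$, if a candidate passes then its image contains a lattice. If $X$ is hyperbolic then some candidate passes, and every candidate which passes is discrete and faithful, with $D$ as a Dirichlet polyhedron if it arose from a correct run of Theorem \ref{Ball}. In particular we can compute the holonomy and a Dirichlet polyhedron.
\end{theorem}

\begin{proof}
Suppose $\rho'$ passes. The face pairings preserve distance to $x$. This distance therefore descends to a proper 1-Lipschitz function on the glued polyhedron, which is consequently complete. Poincar\'e's Polyhedron Theorem \cite{EP} then says that the $\rho'(a_F)$ generate a lattice $\Lambda$ with fundamental domain $D$, presented by the face and edge relations.

Now let $X$ be hyperbolic. The discrete faithful candidate $\rho$ passes by Lemma \ref{Dirichlet}. If $\rho'$ passes, then the relations of $\Lambda$ hold in $\Gamma$, since tuples determine elements. So there is a homomorphism $s:\Lambda\to\Gamma$ with $\rho'\circ s$ the inclusion of $\Lambda$ in $PSL_2(\C)$. Thus $\rho(s\Lambda)$ is a torsion free Kleinian group isomorphic to a lattice. Its compact core has Euler characteristic zero, so it is itself a lattice, and $s\Lambda$ has finite index in $\Gamma$.

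By Mostow--Prasad rigidity we may conjugate by an isometry so that $\rho'$ and $\rho$ agree, as actions on $\h^3$, on a normal subgroup of finite index. Its image has trivial centraliser, so they agree on all of $\Gamma$. Hence $\rho'$ is discrete and faithful. The results of Section \ref{SecThick} therefore apply to $\rho'$, the run was correct, and $D$ is its Dirichlet polyhedron.
\end{proof}

We can also arrange that the holonomy respects the orientation of $X$. Cone off the boundary, send the cone points to their parabolic fixed points, and send the other vertices equivariantly to the sphere at infinity. The signed volumes of the resulting ideal tetrahedra add up to $\pm\vol(X)$ \cite{NY}. They are values of the Bloch--Wigner dilogarithm, and since $\vol(X)$ is bounded below, a rough evaluation gives the sign. If it is negative we replace the holonomy by its complex conjugate.

\begin{theorem}\label{Isometries}
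Let $X_1,X_2$ be oriented, with hyperbolic interiors and $O(t)$ tetrahedra. We can compute a list containing exactly the orientation preserving isometries $X_1\to X_2$, possibly with repetitions. For each we can compute the induced bijection of boundary tori and the induced maps on their homology.
\end{theorem}

\begin{proof}
Regard $\Gamma_1,\Gamma_2$ as subgroups of $PSL_2(\C)$, with points $x_i$ and sets $A_i(r)$ from Theorem \ref{Ball}. Any isometry has a lift $g$ with $d(gx_1,x_2)\leq D_0+6$. With $r_1=r_0+2D_0+12$, this lift satisfies
\[ gA_1(r_0)g^{-1}\subset A_2(r_1),\qquad g^{-1}A_2(r_0)g\subset A_1(r_1). \]
Conversely, any $g$ satisfying these inclusions conjugates $\Gamma_1$ onto $\Gamma_2$. Fix two non-commuting elements of $A_1(r_0)$. They have trivial common centraliser, so $g$ is determined by their images. We try all pairs in $A_2(r_1)$, solve for $g$, and test the inclusions. We keep those $g$ with $d(gx_1,x_2)=O(t)$, the constant being large enough to include the lifts above.

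Let $H$ be the horoball which Theorem \ref{Ball} assigns to a boundary torus of $X_1$. Then $gH=\gamma H'$ for some $\gamma\in\Gamma_2$ and one of the horoballs $H'$ assigned to $X_2$. Both $x_2$ and $\gamma^{-1}x_2$ are within $O(t)$ of the horosphere $\partial H'$. By Lemma \ref{Geometry}(3) we may change $\gamma$ by an element stabilising $H'$ so that $\gamma\in A_2(O(t))$. We find $\gamma$ and $H'$ by search. Conjugation by $\gamma^{-1}g$ identifies the two groups of translations, and linear algebra gives its matrix.
\end{proof}

This completes the proof of Theorem \ref{IntroHyp}.

\section{Seifert Fibred Pieces}\label{SecSeifert}

We first fix conventions. Let $N$ be an oriented Seifert fibred space with boundary, orientable base and oriented fibre $h$. Choose on each boundary torus $T$ a class $d_T\in H_1(T;\Q)$ with $d_T\cdot h=1$. The \emph{Euler number} $e$ relative to these classes is defined by $\sum d_T=eh$ in $H_1(N;\Q)$. For non-orientable base we take half the value in the double cover with orientable base.

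Adding $\lambda h$ to some $d_T$ adds $\lambda$ to $e$. The Euler number is additive under gluings which match the fibres and the slopes of the $d_T$, and this extends the definition to closed manifolds. The \emph{type} of an exceptional fibre is the Euler number modulo $1$ of a fibred neighbourhood, relative to an integral class. The \emph{Seifert data} of $N$ consist of the base surface, the types, the fibre slopes on the boundary and the Euler number.

Write $W$ for the twisted $I$-bundle over the Klein bottle. It has two fibrations, one over the M\"obius band and one over the disc with two cone points of order two.

\subsection{Pieces with Boundary}

\begin{lemma}\label{Bounded}
Let $N$ be an atoroidal piece from Theorem \ref{IntroCut} with non-empty boundary. We can decide whether $N$ is hyperbolic, $T^2\times I$, $W$ or another Seifert fibred space. In the last two cases we can compute the Seifert data of all its fibrations.
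\end{lemma}

\begin{proof}
By geometrisation, $N$ is either hyperbolic or Seifert fibred over a pair of pants, an annulus with at most one cone point, or a disc with two cone points. Only in the Seifert fibred cases does it contain an essential annulus.

We search for a vertex annulus $A$ whose boundary curves are essential in $\partial N$, and which is either non-separating or fails to induce an isomorphism on $H_1$ with both of its sides. Such an annulus is essential. Conversely, inspection shows that every essential annulus in the listed spaces has this property. By Theorem \ref{JT}, the search succeeds exactly when $N$ is Seifert fibred.

If $N$ has two or three boundary tori, the homology of each injects into $H_1(N)$. We have $N=T^2\times I$ exactly when these maps are onto. Otherwise $A$ is vertical, and its core determines the fibre slope on each torus. Homology then gives the Euler number, and also the type of the exceptional fibre if there is one.

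Suppose $\partial N$ is connected. If $A$ separates, then it is vertical and cuts $N$ into two fibred solid tori, and again homology gives all the data. We have $N=W$ exactly when both types are $1/2$ or $A$ is non-separating. In that case the two fibre slopes are the eigenvectors of the deck transformation of the double cover $T^2\times I$. The fibre over the M\"obius band is the one which is torsion in $H_1(W)$. Each fibration has Euler number zero relative to the fibre of the other.
\end{proof}

\subsection{Closed Pieces}

A closed irreducible atoroidal manifold $N$ which is not hyperbolic is either spherical, or Seifert fibred over a Euclidean or hyperbolic sphere with three cone points. In the second case we call it \emph{triangular}. Then $\Gamma=\pi_1N$ is a central extension of a triangle group $\Delta$, and so acts on the Euclidean or hyperbolic plane. We call this the \emph{base action}.

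In neither case does the image of a representation to $PSL_2(\C)$ contain a lattice. Indeed, the image is finite, or has non-trivial centre, or is generated by $a,b$ with $a$, $b$ and $ab$ of finite order, in which case all its traces are real. So Theorem \ref{Verify} decides whether a closed atoroidal piece is hyperbolic.

\begin{lemma}\label{Base}
Let $N$ be spherical or triangular, with $O(t)$ tetrahedra. We can decide which. If $N$ is triangular, we can compute the base action so that the generators move a basepoint an exponential distance, and we can list the cone points within bounded distance of the convex hull of any four points at exponential distance from the basepoint.
\end{lemma}

\begin{proof}
Suppose first that the base is hyperbolic. Triangle groups are rigid, so some candidate $\rho$ in $SO^+(2,1)$ is conjugate to the base action. Its field of definition contains $\cos(2\pi/\alpha)$ for each cone order $\alpha$, so these orders are exponential. The triangles of the associated tiling therefore have diameter $O(t)$, and their area is at least $\pi/42$. It follows that at most $2^{O(t)}e^r$ elements of $\Delta$ take a given point into a given ball of radius $r$.

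For a triangle group in standard position with exponential orders, we can walk from tile to tile along any segment of exponential length. This allows us to test whether a given matrix belongs to the group. It also lists the required cone points, since the convex hull of four points lies within bounded distance of its boundary. So our task is to conjugate $\rho$ into standard position.

A straight map descends to a proper map $f:N^*\to\h^2$, where $N^*=\tilde N/\ker\rho\cong\h^2\times S^1$. It is properly homotopic to the projection, so its degree generates $H_c^2(N^*)=\Z$. Let $B$ be a ball of radius $R$. Some component of the union of the simplices meeting $f^{-1}(B)$ has non-zero degree, and so covers $B$. After translating $B$, this component contains an orbit representative $v$.

Search outwards from $v$ along edges, visiting only vertices $u$ with $d(x_u,x_v)\leq2R+1$. For $R=O(t)$ there are exponentially many such vertices, and the search finds at least $ce^R$ of them for a universal $c>0$. At least $ce^R/n$ lie in one orbit. This gives that many elements of $\rho(\Gamma)$ which move a common point by $O(R)$. An abelian subgroup of $\Delta$ is cyclic. By the count above, it either has exponential order or is generated by a translation of length at least $2^{-O(t)}$. So it contains at most $2^{O(t)}R$ of these elements. Taking $R$ to be a large multiple of $t$, we find two which do not commute.

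Some conjugation into standard position takes this pair to elements moving the basepoint by $O(t)$, and it is determined by their images. So we try every candidate, starting vertex, pair found, triple of exponential orders, and pair of images. We keep those conjugates of candidates which land in the standard group $\Delta'$. This gives a list of homomorphisms $\Gamma\to\Delta'$ with non-abelian image. If the base is hyperbolic, the list contains the base action.

Consider any member of the list, now with no assumption on $N$. A non-abelian Fuchsian group is infinite and centreless, so $N$ is triangular and the map factors through $\Delta$. As $\Delta$ has Serre's property FA, the image is not a free product of cyclic groups, and hence has finite index in $\Delta'$. In particular the base is hyperbolic. Take a surface subgroup of finite index and genus $g$ in the image. Its preimage in $\Delta$ is the group of an orbifold of genus at least $g$. So $\h^2/\Delta$ has at least the area of $\h^2/\Delta'$. If equality holds, the map is onto and the preimage is a surface group of genus $g$, so the Hopf property shows that $\Delta\to\Delta'$ is an isomorphism. We therefore choose a member whose target has greatest area.

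If the list is empty, then $N$ is spherical or has Euclidean base. Run through the non-trivial characters $\chi$ of $\Gamma$ with values in the fourth or the sixth roots of unity, looking for one with $H^1(\Gamma;\C_\chi)\neq0$. One exists exactly when the base is Euclidean. Cramer's rule then gives a non-trivial cocycle whose values on the generators are Gaussian or Eisenstein integers of exponential size. It defines a discrete action on $\C$ with infinite centreless image. Every proper quotient of $\Delta$ is finite, so this is the base action. Its translation lattice is generated by the Schreier generators of $\ker\chi$, and from this we can list the cone points.
\end{proof}

\begin{lemma}\label{Triangular}
We can compute the Seifert data of an oriented triangular manifold $N$.
\end{lemma}

\begin{proof}
Let $\alpha_1,\alpha_2,\alpha_3$ be the cone orders. Construct an equivariant map $f$ from $\tilde N$ to the plane which is projective on each of the original tetrahedra, using the Klein model in the hyperbolic case. Place the vertices one orbit at a time, within a unit ball, so that no edge passes through a cone point. By Lemma \ref{Base}, each vertex has to avoid only exponentially many known lines.

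The preimage of a cone point in a tetrahedron is now empty or a segment joining two faces. So the preimage of the $i$-th orbit of cone points projects to an oriented link $L_i\subset N$ with exponentially many segments. The holonomy of each component of $L_i$ is a rotation about a cone point. Let $\theta_i$ be the sum of the rotation angles, modulo $2\pi$.

The plane is contractible, so $f$ is equivariantly homotopic to the lift of the Seifert projection. A homotopy transverse to the cone points gives three disjoint cobordisms in $N\times I$, from the $L_i$ to the exceptional fibres. On each cobordism the rotation angle is a homomorphism from $H_1$. Hence $\theta_i$ is the angle through which a transverse disc turns along the $i$-th exceptional fibre, and this determines the type of that fibre.

If $H_1(N;\Q)\neq0$ then $e=0$. Otherwise the cobordisms show that $\operatorname{lk}(L_1,L_2)$ is the linking number of two exceptional fibres. Up to a universal sign this is $1/(\alpha_1\alpha_2e)$, which determines $e$.
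\end{proof}

\begin{lemma}\label{Spherical}
Given oriented spherical manifolds with $O(t)$ tetrahedra, we can recognise $S^3$ among them and compare them up to orientation preserving homeomorphism.
\end{lemma}

\begin{proof}
By Jordan's theorem, $\Gamma$ has an abelian subgroup of bounded index. The corresponding cover has $O(t)$ tetrahedra, so Hadamard's inequality shows that $|\Gamma|$ is exponential. Representations of finite groups are rigid, so some candidate in $SO(4)$ is faithful. We enumerate all the images and take the largest. This gives the multiplication table of $\Gamma$, which recognises $S^3$ and lets us construct covers.

Suppose $N=L(p,q)$, and let $a,b\in H_1(N)$ be the classes of the cores of the two Heegaard solid tori. For each non-trivial character $\chi$ of $H_1(N)$ we compute the Reidemeister torsion, whose modulus is $|\chi(a)-1|\,|\chi(b)-1|$. By Franz's independence lemma \cite{Cohen}, these numbers determine $\{\pm a,\pm b\}$ among the generators, so we find $a$ and $b$ by trial. Up to a universal sign, their self-linking numbers are $q/p$ and $q'/p$, where $qq'\equiv1\pmod p$. These determine the oriented lens space.

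If $\Gamma$ is not cyclic then it determines $N$ up to orientation, and it has two generators, so we can test for isomorphism by trial. By the classification of these groups, a Sylow 2-subgroup is either cyclic of order at least four or generalised quaternion. In the first case all subgroups of order four are conjugate. In the second, the Sylow subgroup is conjugate in $O(4)$ into $SU(2)$, where its cyclic subgroups of order four are conjugate. Either way, all covers of $N$ with fundamental group $\Z/4$ are the same oriented lens space. This is $L(4,1)$ for one orientation of $N$ and $L(4,3)$ for the other, and we can tell which.
\end{proof}

\section{Comparing the Manifolds}\label{SecCompare}

It remains to reassemble the pieces. Let $N$ be one of the irreducible summands with incompressible boundary from Theorem \ref{IntroCut}.

\begin{lemma}\label{Sort}
We can decide which one of the following holds, and compute the data named.
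\begin{enumerate}
\item $N$ is spherical, closed hyperbolic, or $T^2\times I$.
\item $N$ is a closed aspherical Seifert fibred space, with its Seifert data.
\item $N$ is a torus bundle, with monodromy $A$ satisfying $|\operatorname{tr}A|>2$.
\item None of these holds. We obtain the JSJ decomposition, with triangulations of the hyperbolic pieces, Seifert data for the others, and the gluing matrices.
\end{enumerate}
\end{lemma}

\begin{proof}
If $N$ is closed and was not cut, use Section \ref{SecSeifert}. Otherwise identify the pieces by Lemma \ref{Bounded}, and remove each $T^2\times I$ by composing gluing maps. If no piece is left, then $N$ is $T^2\times I$ or a torus bundle with known monodromy $A$. When $|\operatorname{tr}A|\leq2$ we conjugate $A$ into standard form, and read off the Seifert data from \cite[Section 2.2]{Hatcher}.

If pieces remain, reglue every torus across which the fibres match. Here a copy of $W$ may use either of its fibrations; this causes no conflict, as $\partial W$ is connected. The data of a union are easily found. Types are collected and Euler numbers are added. The base is determined by its Euler characteristic, its number of boundary components, and whether the fibres can be coherently oriented. If we obtain a closed Seifert fibred space, we are in case (2). Otherwise no piece is $T^2\times I$ and no fibres match, so the remaining tori are the JSJ tori \cite[Proposition 1.6.2]{AFW}.
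\end{proof}

Manifolds of type (1) are compared using Lemma \ref{Spherical} and Theorem \ref{Isometries}. For type (2), the Seifert data are a complete invariant of the oriented manifold, apart from one coincidence: the fibration over the Klein bottle with no exceptional fibres and $e=0$ has the same total space as the fibration over $S^2(2,2,2,2)$ with $e=0$ \cite[Theorem 2.3]{Hatcher}. For type (3) the fibration is unique. Monodromies $A,A'$ give the same oriented manifold exactly when $A'$ is conjugate in $SL_2(\Z)$ to $A$ or to $JA^{-1}J$, where $J=\operatorname{diag}(1,-1)$. Continued fractions decide this in time polynomial in the number of bits.

The last case is an effective form of Waldhausen's classification of graph manifolds \cite{Waldhausen}, with hyperbolic pieces allowed.

\begin{lemma}\label{Graphs}
We can decide whether two manifolds $N_1,N_2$ of type (4) are related by an orientation preserving homeomorphism.
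\end{lemma}

\begin{proof}
Call a JSJ piece \emph{rigid} if it is hyperbolic or $W$, and \emph{flexible} otherwise. A flexible piece has a unique Seifert fibration up to isotopy. Using Theorem \ref{Isometries}, choose one model for each oriented homeomorphism type of rigid piece which occurs. Number its boundary tori and fix a basis for the homology of each. For $W$ we use the two fibres as a basis.

A \emph{marking} of a rigid piece is the numbering and the bases induced by an orientation preserving homeomorphism from its model. There are two markings of $W$. For a hyperbolic piece $X$, Mostow--Prasad rigidity and Theorem \ref{Isometries} let us list the markings. There are $O(\vol X)$ of them, since the volumes of hyperbolic 3-orbifolds are bounded below. A marking of a flexible piece is an orientation $h_T$ of the fibre on each boundary torus $T$, required to be coherent if the base is orientable. The number of tori and the total volume are $O(t)$, so there are exponentially many ways to mark all the pieces of $N_i$.

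Suppose all pieces are marked, and let $T$ be a torus of a flexible piece which is glued to a torus $T'$. Then $T'$ provides a class $s$ not parallel to $h_T$: we take $h_{T'}$ if $T'$ belongs to a flexible piece, and otherwise the first basis vector not parallel to $h_T$. Let $d_T$ be the unique integral class with
\[ \frac{s}{s\cdot h_T}=d_T+\lambda h_T,\qquad0\leq\lambda<1. \]
Now both sides of every JSJ torus carry a basis.

Form a graph with a vertex for each piece and for each boundary torus of a piece. Join each torus to its piece, and to the torus to which it is glued, if any. Colour a torus by its gluing matrix and, on a rigid piece, by its number. Colour a rigid piece by its model. Colour a flexible piece by its base, its types and, if all of its boundary tori are glued, its Euler number relative to the $d_T$.

Fix a marking of $N_1$. We claim that $N_1\cong N_2$ exactly when some marking of $N_2$ gives an isomorphic coloured graph. A homeomorphism can be isotoped to preserve the JSJ tori and the fibrations of the flexible pieces, and it then transports the marking and the graph.

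Conversely, suppose the graphs are isomorphic. It is enough to find homeomorphisms between corresponding pieces which respect the bases on the glued tori, since these then agree up to isotopy on each JSJ torus. For rigid pieces they exist by the definition of a marking. For a flexible piece, drill out the exceptional fibres, and also one regular fibre if all its boundary tori are glued. The $d_T$ extend to a section of the remaining circle bundle, and we may choose the section so that the filling slopes are determined by the colour. The two bases are homeomorphic by a map inducing the prescribed bijection of boundary circles and respecting their orientations. This uses coherence when the bases are orientable, and is automatic when they are not. The map lifts to the bundles and extends over the fillings, which proves the claim.

The graphs have $O(t)$ vertices, so each isomorphism test takes time $2^{O(t)}$ by \cite{BL}.
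\end{proof}

\begin{mainagain}
Let $M_1$ and $M_2$ be compact connected oriented 3-manifolds whose boundaries are empty or unions of tori, each triangulated by at most $t$ tetrahedra. In time $2^{O(t)}$ we can decide whether there is an orientation preserving homeomorphism between them, and hence also whether they are homeomorphic.
\end{mainagain}

\begin{proof}
Apply Theorem \ref{IntroCut} to both manifolds. Sort the summands using Lemma \ref{Sort}, and discard the 3-spheres using Lemma \ref{Spherical}. By the uniqueness of oriented prime decompositions, $M_1\cong M_2$ exactly when they have the same numbers of solid torus and $S^1\times S^2$ summands, and the other summands can be matched in homeomorphic pairs. This takes $O(t^2)$ comparisons, and we have shown that each takes time $2^{O(t)}$. For the unoriented problem, run the algorithm a second time with the orientation of $M_2$ reversed.
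\end{proof}

\begin{proof}[Proof of Corollary \ref{Knots}]
From a diagram with $c$ crossings one constructs in polynomial time an oriented triangulation of the knot exterior with $O(c)$ tetrahedra \cite{HLP}. By the theorem of Gordon and Luecke \cite{GL}, two knots are isotopic exactly when their exteriors are related by an orientation preserving homeomorphism.
\end{proof}

\end{document}
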